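\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\overline{K}_N}

\title{Capacity and Gardner volume of a diluted perceptron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the cone cut out of $\R^N$ by about $\alpha N$ random homogeneous linear inequalities, each involving $p\ge3$ coordinates with i.i.d.\ symmetric coefficients. We show that the cone becomes empty at exactly twice the satisfiability threshold of random $p$-XORSAT. At every smaller density, its Gaussian measure has an exponential rate, given by the zero-temperature limit of the replica symmetric formula, and the coordinates of a random point of the cone are asymptotically independent. These are the diluted counterparts of the theorems of Cover and of Shcherbina and Tirozzi, and they answer a question of Talagrand for such half-spaces. The main step is an $\ell^2$ estimate on Lagrange multipliers, obtained from the variance recursion of the diluted quadratic model at half the density.
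\end{abstract}

\section{Introduction}

Diluted mean-field models, in which a spin takes part in a bounded number of interactions on average, are by now rather well understood at positive temperature. The cavity ansatz of M\'ezard and Parisi \cite{MP} has been confirmed for general interactions at high temperature and at subcritical density \cite{BCS24,Tal}. Very recently, their free energy formula was proved at all temperatures for a class of Ising models \cite{OAI,Pan}. Much less is known when the interactions are hard constraints. One constraint can then lower the logarithm of the partition function by an unbounded amount, and a formula at positive temperature only describes configurations that satisfy almost all of the constraints.

Among fully connected models, the basic example in which hard constraints can be handled is the spherical perceptron, the intersection of the sphere of $\R^N$ with $\alpha N$ random half-spaces. Wendel \cite{Wen} and Cover \cite{Cov} showed that, for half-spaces through the origin, the intersection is nonempty up to $\alpha=2$. Gardner \cite{Gar} predicted the exponential rate of its volume, and her formula was proved by Shcherbina and Tirozzi \cite{ST}, see also \cite{Tal}. The proof replaces the constraints by a convex energy, solves the resulting Shcherbina--Tirozzi (ST) model, and then removes the temperature. See \cite{CCM} for recent progress on the ST model.

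Talagrand asked for the analogous result when each constraint involves only $p$ coordinates \cite[Research Problems 6.7.1 and 6.7.2]{Tal}, and studied the diluted ST model as a softened version of this question. Biswas, Chen and Sen solved the diluted ST model with quadratic Hamiltonian at every temperature \cite{BCS}. They later computed the volume for a continuous hardcore model at subcritical density \cite{BCS24}. For sparse random linear inequalities on a cube, Gamarnik \cite{Gam} proved that approximate feasibility has a threshold, without locating it. To our knowledge, neither the capacity of the diluted spherical perceptron nor its volume up to the capacity has been determined.

In this paper we determine both, for half-spaces through the origin. The capacity is twice the $p$-XORSAT threshold and does not depend on the law of the coefficients. Below it, the limits $N\to\infty$ and $\beta\to\infty$ commute, so that the replica symmetric formula gives the volume. The quadratic model of \cite{BCS} drives the whole proof. A symmetry in the signs turns inequalities at density $\alpha$ into equalities at density $\alpha/2$, and the equalities form the quadratic model at zero temperature.

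Several of our tools come from earlier work. Counting regions by deletion and restriction is classical \cite{Cov,Zas}, and the identity in Lemma~\ref{lem:signs}(a) is close in spirit to \cite{KS}. Reading the rank of a sparse matrix from a resolvent recursion goes back to Bordenave, Lelarge and Salez \cite{BLS}. The use of expansion to show that kernel vectors are spread out is standard in compressed sensing \cite{BGIKS}. At positive temperature we use Langevin dynamics to localize a log-concave measure, as Montanari and Ren do in \cite{MR}; see \cite{LRW} for local limits of such dynamics.

\subsection{The model and main results}

Fix an integer $p\ge3$ and a symmetric law $\mathcal D$ on $\R$ such that $\E g^2<\infty$ and $\E|\log|g||<\infty$ for $g\sim\mathcal D$. Gaussian and Rademacher laws are examples. A \emph{system of density $\alpha$} consists of a Poisson$(\alpha N)$ number $M$ of i.i.d.\ vectors $v_1,\dots,v_M\in\R^N$. Each has $p$ nonzero entries, which are i.i.d.\ with law $\mathcal D$ and sit at uniformly chosen distinct positions. Let $\eta_N$ be the standard Gaussian measure on $\R^N$ and put
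\[
K_N=\{x\in\R^N:\ v_k\cdot x>0\text{ for all }k\le M\},\qquad V_N=\eta_N(K_N).
\]
Since $K_N$ is a cone, $V_N$ is also the fraction of the unit sphere that satisfies the constraints. We write w.h.p.\ for ``with probability tending to one as $N\to\infty$''.

For $\kappa>0$, let
\[
A(\kappa)=\frac{\kappa}{p(1-e^{-\kappa})^{p-1}},\qquad \rho(\kappa)=\frac{\kappa(1-e^{-\kappa})}{1-e^{-\kappa}-\kappa e^{-\kappa}}.
\]
The function $\rho$ is the mean of a Poisson$(\kappa)$ variable conditioned to be at least $2$, so it increases from $2$ to $\infty$. Define $\kappa_*$ by $\rho(\kappa_*)=p$, and set $\alpha_*=A(\kappa_*)$. This is the satisfiability threshold of random $p$-XORSAT \cite{DGM,PS}.

\begin{theorem}[Capacity]\label{thm:cap}
If $\alpha<2\alpha_*$, then $K_N\neq\emptyset$ w.h.p. If $\alpha>2\alpha_*$, then there is $c>0$ such that, w.h.p., every $x\in\R^N$ has $v_k\cdot x\le0$ for at least $cN$ indices $k$.
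\end{theorem}

For $p=3,4,5$ the capacity $2\alpha_*$ is about $1.8359$, $1.9535$, $1.9849$, and it tends to Cover's value $2$ as $p\to\infty$. By Gordan's theorem, it is also the density at which the convex hull of the $v_k$ absorbs the origin.

To state the volume formula, let $u_k=v_k/|v_k|$ and $W(t)=\sqrt{1+\min(t,0)^2}-1$. The function $W$ is convex and vanishes exactly on $[0,\infty)$, and both $W$ and $W'$ are $1$-Lipschitz. For $\beta>0$, define
\[
Z_N(\beta)=\int \exp\Bigl(-\beta\sum_{k\le M}W(u_k\cdot x)\Bigr)\eta_N(dx).
\]
Let $\mu_{N,\beta}$ be the associated Gibbs measure. Let $\mu_N$ be $\eta_N$ conditioned on $K_N$, with $\mu_N=\eta_N$ if $K_N$ is empty. A superscript $(n)$ denotes the marginal on the first $n$ coordinates. Spaces of probability measures carry the weak topology.

Let $\hat g=g/|g|$, where $g\in\R^p$ has i.i.d.\ entries of law $\mathcal D$. Given a law $\pi$ on $\mathcal P(\R)$, take i.i.d.\ $m_1,m_2,\ldots\sim\pi$ independent of $\hat g$, and put
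\[
\psi(t)=\int e^{-\beta W(\hat g\cdot(x_1,\dots,x_{p-1},t))}\,m_1(dx_1)\cdots m_{p-1}(dx_{p-1}).
\]
Define $T_{\alpha,\beta}(\pi)$ as the law of the probability measure proportional to $\prod_{k\le R}\psi_k(t)\,\eta_1(dt)$, where the $\psi_k$ are i.i.d.\ copies of $\psi$ and $R$ is an independent Poisson$(\alpha p)$ variable.

\begin{prop}[Positive temperature]\label{prop:soft}
For all $\alpha,\beta>0$, the map $T_{\alpha,\beta}$ has a unique fixed point $\pi(\alpha,\beta)$. For every $n$, the random measure $\mu_{N,\beta}^{(n)}$ converges in law to $m_1\otimes\dots\otimes m_n$, where the $m_j$ are i.i.d.\ with law $\pi(\alpha,\beta)$. Moreover, $N^{-1}\log Z_N(\beta)$ converges in probability to
\begin{equation}\label{eq:F}
F(\alpha,\beta)=\int_0^\alpha\E\log\int e^{-\beta W(\hat g\cdot x)}\,m^s_1(dx_1)\cdots m^s_p(dx_p)\,ds,
\end{equation}
where $m_1^s,\dots,m_p^s$ are i.i.d.\ with law $\pi(s,\beta)$ and independent of $\hat g$.
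\end{prop}

As $Z_N(\beta)$ decreases in $\beta$, the limit $F(\alpha)=\lim_{\beta\to\infty}F(\alpha,\beta)$ exists in $[-\infty,0]$. This is the replica symmetric prediction for the volume. Our main theorem says that it is correct and that it detects the capacity.

\begin{theorem}[Gardner formula]\label{thm:vol}
If $\alpha<2\alpha_*$, then $F(\alpha)$ is finite and
\[
\frac1N\log V_N\longrightarrow F(\alpha)\quad\text{in probability}.
\]
In this case $\pi(\alpha,\beta)$ has a weak limit $\pi(\alpha)$ as $\beta\to\infty$, and for every $n$, $\mu_N^{(n)}$ converges in law to a product of $n$ i.i.d.\ measures with law $\pi(\alpha)$. If $\alpha>2\alpha_*$, then $F(\alpha)=-\infty$.
\end{theorem}

Together with Theorem~\ref{thm:cap}, this shows that $N^{-1}\log V_N\to F(\alpha)$ for every $\alpha\ne2\alpha_*$.

\subsection{Open problems}

We do not treat the critical density. We also do not treat nonzero margins or general convex constraints, for which the sign symmetry used here is not available. In addition, we obtain $\pi(\alpha)$ and $F(\alpha)$ as limits and do not analyze the cavity equation at $\beta=\infty$ directly. We expect the following.

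\begin{conjecture}
Let $\alpha<2\alpha_*$, and replace $e^{-\beta W(t)}$ by $\1\{t>0\}$ in the definition of $T_{\alpha,\beta}$. Then $\pi(\alpha)$ is the only fixed point with $\E\int t^2m(dt)<\infty$, and the same replacement in \eqref{eq:F} gives $F(\alpha)$.
\end{conjecture}

\subsection{Structure of the paper}

Section~\ref{sec:sketch} outlines the argument and fixes notation. Section~\ref{sec:quad} studies the quadratic model at zero temperature, and Section~\ref{sec:cap} proves Theorem~\ref{thm:cap}. Section~\ref{sec:box} places a box inside the cone. Section~\ref{sec:hardy} contains the main estimate on multipliers, which Section~\ref{sec:hard} uses to compare $V_N$ with $Z_N(\beta)$. Proposition~\ref{prop:soft} is proved in Section~\ref{sec:soft} and Theorem~\ref{thm:vol} in Section~\ref{sec:final}.

\section{Proof sketch}\label{sec:sketch}

Let $G$ be the $M\times N$ matrix with rows $u_k$, and let $\cK=\{x:Gx\ge0\}$. We call a vector $y\in[0,\infty)^M$ a \emph{multiplier} if $|G^Ty|^2\le N$. Most of the proof consists of estimates that hold for all multipliers at once.

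\subsection{Proof sketch of Theorem \ref{thm:cap}}

Minimize a convex function under one inequality of random sign. The result has the same law as if the inequality were dropped or turned into an equality, each with probability $1/2$. So the cone behaves like the kernel of a random half of the rows of $G$. When $\alpha/2>\alpha_*$ these rows are linearly dependent, and the cone is empty.

When $\alpha/2<\alpha_*$, we use \cite{BCS} to show that the kernel has no frozen coordinates. This yields a point of $\cK$ with a margin in most constraints, so most entries of a multiplier are bounded. Expansion of small sets of constraints then excludes a positive linear relation among the rows.

\subsection{Proof sketch of Theorem \ref{thm:vol}}

Since $V_N\le Z_N(\beta)$, the issue is the reverse inequality. It has three steps.

\smallskip\noindent{\bf (i) The cone is not too thin.} A few very thin directions could change $\log V_N$ by order $N$ without affecting $Z_N(\beta)$. We exclude this by finding a box in $\cK$ whose side lengths have uniformly integrable logarithms.

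\smallskip\noindent{\bf (ii) Almost feasible points are close to the cone.} The Euclidean projection onto $\cK$ moves a point by $G^Ty$ for some $y\ge0$. The danger is that a few violated constraints create large forces $y_k$ that propagate through the whole system. We show that multipliers are square integrable, after truncation, outside a set of bad constraints that does not percolate. The weights in this estimate come from the variance recursion of \cite{BCS}. That recursion has density $\alpha/2$, because moving a coordinate in one direction harms only half of the constraints containing it.

\smallskip\noindent{\bf (iii) Covering.} By (i) and (ii), $e^{o(N)}$ translations suffice to move all almost feasible points into the cone, with little loss of Gaussian weight.

\subsection{Notation}

We call $k\le M$ a constraint and $i\le N$ a variable, and write $i\in k$ if $u_{ki}\ne0$. The degree of $i$ is $d_i$, and $B_n(i)$ is the ball of radius $n$ around $i$ in the resulting hypergraph.

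The local limit is the Galton--Watson hypertree $\T$ with root $o$. In $\T$, each variable has a Poisson$(\alpha p)$ number of child constraints, and each of these carries $p-1$ new variables and an independent copy of $\hat g$. The weighted balls of fixed radius around finitely many given variables converge in total variation to independent balls of $\T$. Consequently, the average over $i$ of a function of $B_n(i)$ with bounded second moment converges in probability to its mean on $\T$. In particular, for all $n$ and $\eps>0$ there is $\delta>0$ such that, w.h.p.,
\begin{equation}\label{eq:balls}
\sum_{i\in H}\bigl(d_i+|B_n(i)|\bigr)\le\eps N\quad\text{whenever }|H|\le\delta N.
\end{equation}
We use the Mecke formula \cite{LP}: the expected sum over a Poisson family equals the mean size of the family times the expected contribution of one added independent member.

A random array $(\chi_j)$ depending on $N$ is called \emph{uniformly integrable} if for every $\eps>0$ there is $\delta>0$ such that, for large $N$ and with probability at least $1-\eps$, every set $J$ of at most $\delta N$ indices has $\sum_{j\in J}|\chi_j|\le\eps N$.

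\section{The quadratic model at zero temperature}\label{sec:quad}

In this section $0<a<\alpha_*$. For $\lambda\ge1$, $\eps\ge0$ and $\nu\in\mathcal P([0,1])$, let $Q_{\lambda,\eps}\nu$ be the law of
\[
\Phi=\Bigl(1+\sum_{k\le R}h_k\Bigr)^{-1},\qquad h_k=\frac{\lambda\zeta_k^2}{\eps+Y_k},\qquad Y_k=\sum_{j=1}^{p-1}\xi_{kj}^2X_{kj}.
\]
Here $R$ is Poisson$(ap)$, the $\zeta_k$ and $\xi_{kj}$ have law $\mathcal D$, the $X_{kj}$ have law $\nu$, and all are independent. We use $1/0=\infty$ and $1/\infty=0$.

We need the following case of \cite[Theorem 1.1]{BCS}, with $\eps=1/(2\beta)$ there. \emph{For $\eps>0$, the map $Q_{1,\eps}$ has a unique fixed point. For a system of density $a$, the $(1,1)$ entry of $(I+\eps^{-1}\sum_kv_kv_k^T)^{-1}$ converges in law to this fixed point.}

For $0\le\delta<1$, let $\Psi_\delta\nu$ be obtained by moving the top $\delta$ of the mass of $\nu$ to the origin. That is, $\Psi_\delta\nu([0,t])=\min\{1,\delta+\nu([0,t])\}$ for $t\in[0,1]$.

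\begin{prop}\label{prop:quad}
{\rm(a)} There is $\lambda>1$ such that, for all small $\delta>0$, the map $\Psi_\delta Q_{\lambda,0}$ has a fixed point $\nu$ with $\nu(\{0\})\le2\delta$.

{\rm(b)} For a system of density $a$, let $P_N$ be the orthogonal projection onto $\ker G$, and let $u_0$ be an independent row. Then $\lim_{r\downarrow0}\limsup_N\P(|P_Nu_0|<r)=0$.
\end{prop}

The maps $Q_{\lambda,\eps}$ and $\Psi_\delta$ preserve the stochastic order and are weakly continuous. Also, $Q_{\lambda,\eps}\nu$ is increasing in $\eps$ and jointly continuous in $(\eps,\nu)$. Hence, for $\eps>0$, the iterates of $\Psi_\delta Q_{\lambda,\eps}$ started from the unit mass at $1$ decrease to a fixed point $\nu^\eps$. As $\eps\downarrow0$, these decrease to a fixed point $\nu$ of $\Psi_\delta Q_{\lambda,0}$.

\begin{lemma}\label{lem:share}
Let $q=\nu(\{0\})$ and $\kappa=apq^{p-1}$. Then
\[
q=\min\{1,\delta+1-e^{-\kappa}\}\quad\text{and}\quad 1-e^{-\kappa}-\kappa e^{-\kappa}\le\lambda a(q^p+p\delta).
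\]
\end{lemma}

\begin{proof}
Couple the inputs $X_{kj}^\eps\sim\nu^\eps$ so that they decrease to $X_{kj}\sim\nu$. Call $k$ frozen if $X_{kj}=0$ for all $j$. The number $R_0$ of frozen indices is Poisson$(\kappa)$. At $\eps=0$ we have $\Phi=0$ exactly when $R_0\ge1$, which gives the first claim.

Now compute $h_k,Y_k,\Phi$ from the inputs $X^\eps_{kj}$, and let $\eps\downarrow0$. Then $h_k\to\infty$ exactly for the frozen $k$. So on $\{R_0\ge1\}$ we have $\Phi\to0$ and $\Phi\sum_{k\text{ frozen}}h_k\to1$. By the Mecke formula, with $0$ denoting an added index,
\[
\P(R_0\ge2)=\lim_{\eps\downarrow0}\E\Bigl[\1\{R_0\ge2\}\,\Phi\sum_{k\text{ frozen}}h_k\Bigr]
=\lim_{\eps\downarrow0}ap\,\E\Bigl[\1\{R_0\ge1,\ 0\text{ frozen}\}\frac{h_0\Phi}{1+h_0\Phi}\Bigr].
\]
For every $t>0$, the right side is at most
\[
\limsup_{\eps\downarrow0}\ \lambda ap\,\E\Bigl[\frac{\zeta_0^2\Phi}{\eps+Y_0+\zeta_0^2\Phi}\,\1\{\Phi,X^\eps_{01},\dots,X^\eps_{0,p-1}\le t\}\Bigr].
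\]
The law of $\Phi$ is within total variation distance $\delta$ of $\nu^\eps$, so we may replace $\Phi$ by a variable of law $\nu^\eps$ at a cost of $\lambda ap\delta$. By the symmetry among the $p$ terms of the denominator, the expectation is then at most $\nu^\eps([0,t])^p/p$. Let $\eps\downarrow0$ and then $t\downarrow0$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:quad}]
We first check that $A$ increases on $[\kappa_*,\infty)$. With $t=(e^\kappa-1)/\kappa$, we have $\rho(\kappa)=\kappa t/(t-1)$, and $A'(\kappa)>0$ if and only if $t>p-1$. The inequality $2\sinh(\kappa/2)>\kappa$ gives $t^2>e^\kappa=1+\kappa t$, so $\rho(\kappa)<t+1$. Thus $\rho(\kappa)\ge p$ implies $A'(\kappa)>0$.

Since $a<\alpha_*$, it follows that $\rho<p$ on the set $\{\kappa>0:A(\kappa)=a\}$. This set is compact because $A\to\infty$ at $0$ and at $\infty$. Choose $\lambda>1$ with $\lambda\rho<p$ on it.

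Let $\bar q$ be a limit point of $q$ as $\delta\downarrow0$. If $\bar q>0$, then Lemma~\ref{lem:share} shows that $\kappa=ap\bar q^{\,p-1}$ satisfies $\bar q=1-e^{-\kappa}$, $A(\kappa)=a$ and $\lambda\rho(\kappa)\ge p$. This is impossible, so $q\to0$. Since $q\le\delta+apq^{p-1}$ and $p\ge3$, we get $q\le2\delta$ for small $\delta$. This proves (a).

For (b), take $\lambda=1$ and $\delta=0$. The same argument gives $\nu(\{0\})=0$. Let $X^\eps,X_1^\eps,\dots,X_p^\eps$ be i.i.d.\ with law $\nu^\eps$, and let $Y=\sum_{j\le p}\xi_j^2X_j^\eps$. By the Mecke formula and symmetry,
\[
1-\E X^\eps=\E\Bigl[\Phi\sum_kh_k\Bigr]=a\,\E\frac{Y}{\eps+Y}\longrightarrow a\qquad(\eps\downarrow0).
\]
Now $(I+\eps^{-1}\sum v_kv_k^T)^{-1}\ge P_N$ as quadratic forms, and $\E(P_N)_{11}=N^{-1}\E\dim\ker G\ge1-a$. So the $L^1$ distance between the $(1,1)$ entries of the two matrices is at most $\E X^\eps-(1-a)+o(1)$. It follows that $(P_N)_{11}$ converges in law to $\nu$.

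Finally, $\sum_j(P_N)_{1j}^2\le1$ gives $\E(P_N)_{12}^2\le1/(N-1)$. By exchangeability we may assume that $u_0$ is supported on $\{1,\dots,p\}$. Then $|P_Nu_0|^2\ge\min_{j\le p}(P_N)_{jj}-o(1)$ in probability, and (b) follows.
\end{proof}

\section{Random signs and the capacity}\label{sec:cap}

The main result of this section says that most entries of a multiplier are bounded.

\begin{prop}\label{prop:tight}
Let $\alpha<2\alpha_*$. For every $\eps>0$ there is $\theta$ such that, for large $N$ and with probability at least $1-\eps$, every multiplier has at most $\eps N$ entries larger than $\theta$.
\end{prop}

\subsection{Two preliminary lemmas}

\begin{lemma}\label{lem:signs}
Fix $u_1,\dots,u_m\in\R^N$. Let $s_1,\dots,s_m$ be independent uniform signs and let $S$ be a uniformly random subset of $\{1,\dots,m\}$.

{\rm(a)} For every convex $\phi:\R^N\to[0,\infty]$, the two random variables
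\[
\inf\{\phi(x):s_ku_k\cdot x\ge0\text{ for all }k\}\quad\text{and}\quad\inf\{\phi(x):u_k\cdot x=0\text{ for all }k\in S\}
\]
have the same law.

{\rm(b)} The probability that some $x$ has $s_ku_k\cdot x>0$ for all $k$ is at most the probability that $(u_k)_{k\in S}$ is linearly independent.
\end{lemma}

\begin{proof}
(a) Let $m=1$. The smaller of the infima over the two half-spaces is the unconstrained infimum. The larger is the infimum over the hyperplane, because a segment joining the two half-spaces meets the hyperplane and $\phi$ is convex. For general $m$, replace the constraints one at a time, absorbing the other constraints into $\phi$.

(b) For a subspace $E$, let $n_m(E)$ be the number of sign vectors whose strict inequalities have a solution in $E$. Let $n'_m(E)$ be the number of sets $S$ for which the restrictions of $(u_k)_{k\in S}$ to $E$ are linearly independent. If $u_m\perp E$, then $n_m(E)=0$. Otherwise,
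\[
n_m(E)\le n_{m-1}(E)+n_{m-1}(E\cap u_m^\perp),
\]
since a convex set that meets both sides of a hyperplane meets the hyperplane. In this case $n'$ satisfies the same relation with equality. As $n_0=n_0'=1$, induction gives $n_m\le n'_m$.
\end{proof}

\begin{lemma}\label{lem:exp}
For every $\gamma\in(0,1/4]$ there is $\eps_0>0$ such that, w.h.p., every set $B$ of at most $\eps_0N$ constraints has the following properties.

{\rm(a)} At least $|B|/2$ variables belong to exactly one constraint of $B$.

{\rm(b)} There are weights $\omega_{ki}\ge0$, for $k\in B$ and $i\in k$, with $\sum_k\omega_{ki}\le1$ for every $i$ and $\sum_i\omega_{ki}=p-1-\gamma$ for every $k$.
\end{lemma}

\begin{proof}
Let $n=\lfloor(p-1-\gamma)b\rfloor$. The expected number of sets of $b$ constraints that cover at most $n$ variables is at most
\[
\frac{(\alpha N)^b}{b!}\binom Nn\Bigl(\frac nN\Bigr)^{pb}\le\bigl(C(b/N)^\gamma\bigr)^b.
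\]
For small $\eps_0$, the sum over $1\le b\le\eps_0N$ tends to zero. So w.h.p.\ every $B$ with $|B|\le\eps_0N$ covers at least $(p-1-\gamma)|B|$ variables. The number of variables covered once is then at least $2(p-1-\gamma)|B|-p|B|\ge|B|/2$. Part (b) follows from the fractional form of Hall's theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tight}}

Choose an integer $J$ with $a:=\alpha(1+1/J)/2<\alpha_*$, and color the constraints independently and uniformly with $J$ colors. Let $\eps_1>0$. By Proposition~\ref{prop:quad}(b), there is $r>0$ with $\P(|P_Nu_0|<r)\le\eps_1$ for large $N$. Put $\Lambda=1/(r^2\eps_1)$. For a color class $D$, define
\[
\phi(x)=|x|^2+\Lambda\sum_{k\in D}(1-u_k\cdot x)_+\quad\text{if }u_k\cdot x\ge0\text{ for all }k\in D,
\]
and $\phi(x)=\infty$ otherwise. Let $x_D$ be the minimizer of $\phi$ on $\cK$.

The law of the system is unchanged if we give random signs to the rows outside $D$. By Lemma~\ref{lem:signs}(a), $\phi(x_D)$ therefore has the law of the infimum of $\phi$ over $\{x:u_l\cdot x=0,\ l\in S\}$, where $S$ is a uniformly random subset of $D^c$. The constraints in $S\cup D$ form a system of density $a$.

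For $k\in D$, let $u_k'$ be the component of $u_k$ orthogonal to all other rows of $S\cup D$. Put
\[
z=\sum_{k\in D}\frac{u_k'}{|u_k'|^2}\1\{|u_k'|\ge r\}.
\]
Then $u_l\cdot z=0$ for $l\in S$, and $u_k\cdot z=\1\{|u_k'|\ge r\}$ for $k\in D$. Changing the sign of one row $u_k$ changes the sign of the $k$th term of $z$ and leaves the other terms unchanged. So the terms are uncorrelated, and $\E|z|^2\le\E|D|/r^2$. By the Mecke formula, $\E\#\{k\in D:|u_k'|<r\}\le\eps_1\E|D|$. Hence
\[
\E\phi(x_D)\le\E\phi(z)\le2\Lambda\eps_1\alpha N/J.
\]
The point $\bar x=2\sum_Dx_D$ lies in $\cK$ and satisfies
\[
\E|\bar x|^2\le C(\eps_1)N,\qquad\E\#\{k:u_k\cdot\bar x<1\}\le4\alpha\eps_1N.
\]
Take $\eps_1$ small and use Markov's inequality. With probability at least $1-\eps$, we get $|\bar x|^2\le C^2N$ for a constant $C$, and $u_k\cdot\bar x\ge1$ for all but $\eps N/2$ constraints. For any multiplier $y$,
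\[
\sum_{k:\,u_k\cdot\bar x\ge1}y_k\le (G^Ty)\cdot\bar x\le CN.
\]
The claim follows with $\theta=2C/\eps$.\qed

\subsection{Proof of Theorem \ref{thm:cap}}

Let $\alpha<2\alpha_*$. If $K_N=\emptyset$, then Gordan's theorem gives a nonzero $y\ge0$ with $G^Ty=0$. Every positive multiple of $y$ is a multiplier. So by Proposition~\ref{prop:tight}, outside an event of arbitrarily small probability, the support of $y$ has at most $\eps_0N$ elements. By Lemma~\ref{lem:exp}(a), some variable $i$ then belongs to exactly one constraint of the support. This contradicts $(G^Ty)_i=0$.

Let $\alpha>2\alpha_*$, and let $S$ be a uniformly random subset of the constraints. It is a system of density $\alpha/2$. The largest solution $\kappa$ of $A(\kappa)=\alpha/2$ exceeds $\kappa_*$. By \cite{Mol}, see also \cite{DGM}, the $2$-core of the hypergraph of $S$ has w.h.p.
\[
(1-e^{-\kappa}-\kappa e^{-\kappa}+o(1))N\text{ variables}\quad\text{and}\quad\bigl(\kappa(1-e^{-\kappa})/p+o(1)\bigr)N\text{ constraints}.
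\]
Since $\rho(\kappa)>p$, the quantity $\Delta(S)=|S|-\operatorname{rank}(u_k)_{k\in S}$ is at least $c_1N$ w.h.p., for some $c_1>0$.

So w.h.p.\ the rows are such that $\E_S\Delta(S)\ge c_1N/2$ and $M\le2\alpha N$. Adding one element to $S$ changes $\Delta(S)$ by at most one. McDiarmid's inequality then gives $\P_S(\Delta(S)=0)\le e^{-c_2N}$ with $c_2>0$. By Lemma~\ref{lem:signs}(b), at most a fraction $e^{-c_2N}$ of the sign vectors $s$ make the system $(s_ku_k)$ strictly feasible.

Suppose that some $x$ has $s_ku_k\cdot x\le0$ for at most $cN$ indices. Perturbing $x$ off all the hyperplanes, we see that $s$ is within Hamming distance $cN$ of a strictly feasible sign vector. The fraction of such $s$ is at most $e^{-c_2N}\sum_{j\le cN}\binom Mj$, which tends to zero for small $c$. Since $(s_ku_k)$ has the same law as $(u_k)$, the proof is complete.\qed

\section{A box inside the cone}\label{sec:box}

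\begin{prop}\label{prop:box}
Let $\alpha<2\alpha_*$. On the event $K_N\ne\emptyset$, there are a point $x^\circ$ with $|x^\circ|^2=M$ and numbers $r_i\in(0,1]$ such that
\[
x^\circ+\prod_{i\le N}[-r_i,r_i]\subset\cK
\]
and the array $(\log r_i)$ is uniformly integrable. In particular, $N^{-1}\log V_N$ is bounded in probability.
\end{prop}

\begin{proof}
Let $x^\circ$ maximize $\sum_k\log(u_k\cdot x)-|x|^2/2$ over $K_N$. Then $x^\circ=G^Ty$ with $y_k=1/(u_k\cdot x^\circ)$, and so $|x^\circ|^2=M$. Put
\[
r_i=\min\Bigl\{1,\ \min_{k\ni i}\frac1{\sqrt p\,y_k}\Bigr\},\qquad f_k=\log(1+y_k).
\]
The box is contained in $\cK$. Each constraint contains $p$ variables, so it suffices to show that $(f_k)$ is uniformly integrable. The array
\[
\chi_i=\log(1+|x_i^\circ|)+\log(1+d_i)+\max_{k\ni i}\log\frac1{|u_{ki}|}
\]
is uniformly integrable, with the maximum read as $0$ if $d_i=0$. For the first two terms this follows from $|x^\circ|^2=M$ and $\sum_i d_i=pM$. For the third it follows from the law of large numbers, since $\E|\log|\hat g_1||<\infty$.

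Write $f^*(t)$ and $\chi^*(t)$ for the $\lceil tN\rceil$th largest entries of these arrays, or $0$ if there is no such entry. Let $c=1/(4p)$, let $\eps_0$ be given by Lemma~\ref{lem:exp} for $\gamma=1/4$, and let $t_0=\min(\eps_0,\alpha)/4$. We claim that w.h.p.
\begin{equation}\label{eq:step}
f^*(t)\le f^*((1+c)t)+\chi^*(t/4)\qquad\text{for all }0<t\le t_0.
\end{equation}
Let $j=\lceil tN\rceil$ and $j'=\lfloor(1+c)j\rfloor$. Let $B\subset B'$ consist of the $j$ and the $j'$ constraints with the largest $y_k$. At least $j'/2$ variables lie in exactly one constraint of $B'$, and at most $p(j'-j)\le j/4$ of them lie in a constraint of $B'\setminus B$. So one of the remaining ones, say $i\in k$ with $k\in B$, has $\chi_i\le\chi^*(t/4)$. The $i$th coordinate of $x^\circ=G^Ty$ gives
\[
|u_{ki}|\,y_k\le|x_i^\circ|+d_i\max_{l\notin B'}y_l.
\]
Hence $f_k\le\chi_i+\max_{l\notin B'}f_l$, which proves \eqref{eq:step}.

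Iterating \eqref{eq:step} and integrating, we obtain, for $\delta\le t_0$,
\[
\int_0^\delta f^*(t)\,dt\le\delta f^*(t_0)+4\sum_{m\ge0}(1+c)^{-m}\int_0^{\min\{1,(1+c)^m\delta\}}\chi^*(t)\,dt.
\]
By Proposition~\ref{prop:tight}, applied to $y\sqrt{N/M}$, the variable $f^*(t_0)$ is bounded in probability. So is $\int_0^1\chi^*$, which controls the terms with large $m$. Each of the other terms is small for small $\delta$, by the uniform integrability of $\chi$. Thus $(f_k)$ is uniformly integrable.

The last assertion follows from Theorem~\ref{thm:cap} and the bound $V_N\ge(2\pi)^{-N/2}e^{-M-N}\prod_i2r_i$.
\end{proof}

\section{Square integrability of the multipliers}\label{sec:hardy}

Throughout this section $\alpha<2\alpha_*$. We shall define a constant $L$ and, for each $n\ge1$, a set $\cG_n$ of \emph{good} constraints whose variables all have degree at most $L$. The other constraints are called \emph{bad}. For a set $H$ of variables, let $H^+$ be the smallest set with the following two properties: it contains every variable within distance one of $H$, and every bad constraint that meets it is contained in it.

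\begin{prop}\label{prop:hardy}
{\rm(a)} For every $\eps>0$ there is $C$ with the following property. For every $\Theta>0$ there is $n$ such that, for large $N$ and with probability at least $1-\eps$,
\[
\sum_{k\in\cG_n}\min(y_k^2,\Theta)\le CN\qquad\text{for every multiplier }y.
\]

{\rm(b)} For every $\eps>0$ there is $\eps'>0$ such that, for each $n$, w.h.p.\ every $H$ with $|H|\le\eps'N$ has $|H^+|\le\eps N$.
\end{prop}

What matters is that $C$ does not depend on $\Theta$ and that $\eps'$ does not depend on $n$.

\subsection{A recursion on literals}

A \emph{literal} is a pair $\ell=(i,\pm)$, and $\bar\ell$ is its opposite. If $i\in k$, we say that $k$ contains the literal $\ell=(i,\operatorname{sign}u_{ki})$, and we put $b_{k\ell}=|u_{ki}|$. If $y\ge0$ and $w=G^Ty$, then
\begin{equation}\label{eq:lit}
b_{k\ell}\,y_k\le|w_i|+\sum_{l\ni\bar\ell}b_{l\bar\ell}\,y_l\qquad\text{for }\ell=(i,\pm)\in k.
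\end{equation}

Take $\lambda>1$ from Proposition~\ref{prop:quad}(a) with $a=\alpha/2$, and let $L\ge1$ and $\tau\in(0,1)$ be chosen below. Call a constraint $k$ \emph{regular} if $b_{k\ell}\ge1/L$ for all $\ell\in k$. At time $0$, every literal is \emph{alive} and \emph{strong}, and $X_0\equiv1$. Given the state at time $n$, put
\[
\Phi_{n+1}(\ell)=\Bigl(1+\lambda\sum_{l\ni\bar\ell}\frac{b_{l\bar\ell}^2}{\sum_{\ell'\in l\setminus\{\bar\ell\}}b_{l\ell'}^2X_n(\ell')}\Bigr)^{-1}.
\]
The literal $\ell=(i,\pm)$ is alive at time $n+1$ if the following hold.
\begin{itemize}
\item[(A1)] $\Phi_{n+1}(\ell)\ge\tau$.
\item[(A2)] $d_i\le L$, and every $l\ni\bar\ell$ is regular.
\item[(A3)] Every $l\ni\bar\ell$ contains, besides $\bar\ell$, either two literals that are alive at time $n$ or one that is strong at time $n$.
\end{itemize}
It is strong at time $n+1$ if it is alive and the first alternative in (A3) holds for every $l\ni\bar\ell$. Set $X_{n+1}(\ell)=\Phi_{n+1}(\ell)$ if $\ell$ is alive, and $X_{n+1}(\ell)=0$ otherwise. By induction, $X_n$ and the sets of alive and strong literals decrease with $n$.

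The same definitions apply on $\T$. Consider a literal $\ell$ of a child variable of a given constraint $k$, with $\ell\in k$. Its state depends only on the subtree below it, because $k$ does not contain $\bar\ell$. The number of constraints containing $\bar\ell$ is Poisson$(ap)$, and the states of their other literals are i.i.d.\ copies of the state of $\ell$, independent of the coefficients.

\begin{lemma}\label{lem:strong}
Let $C_0=2+\alpha p^2$. For every small $\delta>0$ and every sufficiently large $L$, there is $\tau$ such that, for all $n$, this literal is strong at time $n$ with probability at least $1-C_0\delta$.
\end{lemma}

\begin{proof}
Let $\nu$ be given by Proposition~\ref{prop:quad}(a), and write $Q=Q_{\lambda,0}$. Take $L$ so large that (A2) fails with probability at most $\delta/4$. Take $\tau$ so small that $Q\nu((0,\tau])\le\delta/2$. We show by induction that the assertion holds at time $n$ and that $X_n(\ell)$ stochastically dominates $\nu$. Both are trivial at time $0$.

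Assume them at time $n$. If (A3) fails, then some $l\ni\bar\ell$ has $p-1\ge2$ other literals that are not strong. This has probability at most $ap(C_0\delta)^2$, which is at most $\delta/4$ for small $\delta$. Also, $\Phi_{n+1}(\ell)$ dominates $Q\nu$. So for $t\in[0,1]$,
\[
\P(X_{n+1}(\ell)\le t)\le Q\nu([0,\max(t,\tau)])+\delta/2\le Q\nu([0,t])+\delta.
\]
Thus $X_{n+1}(\ell)$ dominates $\Psi_\delta Q\nu=\nu$. In particular, the probability of not being alive is at most $2\delta$ at times $n$ and $n+1$. If $\ell$ is alive but not strong at time $n+1$, then some $l\ni\bar\ell$ has another literal that is not alive at time $n$. This has probability at most $ap\cdot p\cdot2\delta=\alpha p^2\delta$, which completes the induction.
\end{proof}

Let $\cC$ be the set of regular constraints that contain, at time $n$, two alive literals or one strong literal. Let $\cC_2\subset\cC$ be the set of regular constraints with two alive literals. Define $\cG_n$ as the set of $k\in\cC$ all of whose variables have degree at most $L$.

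\subsection{Proof of Proposition \ref{prop:hardy}(b)}

Consider a path $o=i_0,k_1,i_1,\dots,k_m,i_m$ descending from the root of $\T$. The expected number of such paths is $(\alpha p(p-1))^m$. By the Mecke formula, when we sum over paths, the coefficients along the path and the subtrees hanging from it are independent and have their original laws.

Since $p\ge3$, each $k_t$ has a variable off the path, and we designate one such variable. The constraint $k_t$ is good if it is regular, its variables have degree at most $L$, and the literal of its designated variable is strong. For large $L$, this event fails with probability at most $(C_0+1)\delta$, by Lemma~\ref{lem:strong}. These events are independent for odd $t$. So the probability that a path of $m$ bad constraints starts at $o$ is at most
\[
(\alpha p(p-1))^m\bigl((C_0+1)\delta\bigr)^{m/2}\le2^{-m}
\]
for all $m$ and $n$, provided that $\delta$ is small. We now fix such a $\delta$, together with $L$ and $\tau$.

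By local convergence, w.h.p.\ at most $2^{1-m}N$ variables of the finite system start a self-avoiding path of $m$ bad constraints. Every other variable of $H^+$ is within distance $m+1$ of $H$. Choose $m$ with $2^{1-m}\le\eps/2$ and apply \eqref{eq:balls}.\qed

\subsection{Proof of Proposition \ref{prop:hardy}(a)}

Call a literal \emph{unsettled} if $X_n(\ell)>\sqrt\lambda\,X_{n+1}(\ell)$, or if it is strong at time $n$ but not at time $n+1$. Otherwise call it \emph{settled}. Let $U$ be the number of pairs $(k,\ell)$ with $\ell\in k$ and $\ell$ unsettled. On $\T$, the sequence $X_n(\ell)$ decreases and takes values in $\{0\}\cup[\tau,1]$. So each literal is settled for all large $n$. By local convergence, we can choose $n=n(\Theta)$ such that
\begin{equation}\label{eq:U}
\Theta U\le N\quad\text{w.h.p.}
\end{equation}
From now on, ``alive'' and ``strong'' refer to time $n$ unless we say otherwise. Let $y$ be a multiplier, let $w=G^Ty$, and put
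\[
\hat y_k=\min(y_k^2,\Theta),\qquad\Sigma=\sum_{k\in\cC}\hat y_k.
\]

\smallskip\noindent{\bf Step 1: a local inequality.} For $\ell\in k$, let $e_{k\ell}=b_{k\ell}^2X_n(\ell)y_k^2$. Then $\sum_{\ell\in k}e_{k\ell}\le y_k^2$. If $k$ is regular and $\ell$ is alive, then $e_{k\ell}\ge c_0y_k^2$, where $c_0=\tau/L^2$.

Let $\ell=(i,\pm)\in k$ be alive and settled. Then $\ell$ is alive at time $n+1$, so every $l\ni\bar\ell$ belongs to $\cC$. By \eqref{eq:lit} and the Cauchy--Schwarz inequality,
\[
b_{k\ell}^2y_k^2\le\Phi_{n+1}(\ell)^{-1}\Bigl(w_i^2+\lambda^{-1}\sum_{l\ni\bar\ell}\ \sum_{\ell'\in l\setminus\{\bar\ell\}}e_{l\ell'}\Bigr).
\]
Choose $\chi>1$ with $\chi^2\le\min(\lambda,1+c_0)$. Since $X_n(\ell)\le\sqrt\lambda\,\Phi_{n+1}(\ell)$, we get
\begin{equation}\label{eq:e}
e_{k\ell}\le\sqrt\lambda\,w_i^2+\chi^{-1}\sum_{l\ni\bar\ell}\ \sum_{\ell'\in l\setminus\{\bar\ell\}}e_{l\ell'}.
\end{equation}

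We truncate this inequality without losing the factor $\chi^{-1}$. For any literal $\ell'$, let $\Theta_{\ell'}=\chi\Theta$ if $\ell'$ is strong and $\Theta_{\ell'}=\Theta$ otherwise. Put $\hat e_{l\ell'}=\min(e_{l\ell'},\Theta_{\ell'})$ and $E_l=\sum_{\ell'\in l}\hat e_{l\ell'}$. We claim that for each $l\ni\bar\ell$, with sums over $\ell'\in l\setminus\{\bar\ell\}$,
\[
\min\Bigl(\chi^{-1}\sum_{\ell'}e_{l\ell'},\ \Theta_\ell\Bigr)\le\chi^{-1}\sum_{\ell'}\hat e_{l\ell'}.
\]
This is clear if no term is truncated. If some term is truncated, then $y_l^2\ge\Theta$, and there are two cases.
\begin{itemize}
\item Two of the $\ell'$ are alive. Then $\sum\hat e_{l\ell'}\ge(1+c_0)\Theta\ge\chi\Theta_\ell$.
\item Only one $\ell'$ is alive. It is strong by (A3), so $\sum\hat e_{l\ell'}=\chi\Theta$. Also, $\ell$ is not strong at time $n+1$. Being settled, it is not strong at time $n$, so $\Theta_\ell=\Theta$.
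\end{itemize}
This proves the claim. Since $t\mapsto\min(t,\Theta_\ell)$ is subadditive, \eqref{eq:e} gives
\begin{equation}\label{eq:ehat}
\hat e_{k\ell}\le\sqrt\lambda\,w_i^2+\chi^{-1}\sum_{l\ni\bar\ell}(E_l-\hat e_{l\bar\ell}).
\end{equation}

\smallskip\noindent{\bf Step 2: summation over the large entries.} Let $\gamma\in(0,1/4]$ be fixed below, and take $\eps_0$ from Lemma~\ref{lem:exp}. By Proposition~\ref{prop:tight}, there is $\theta$ such that, with probability at least $1-\eps/2$, the set $B=\{k\in\cC:y_k>\theta\}$ has at most $\eps_0N$ elements for every multiplier $y$. Take the weights $\omega_{ki}$ of Lemma~\ref{lem:exp}(b) for $B$. Write $\hat e_{ki}$ for $\hat e_{k\ell}$, where $\ell$ is the literal of $i$ in $k$, and put $\Gamma_k=\sum_{i\in k}\omega_{ki}\hat e_{ki}$.

Multiply \eqref{eq:ehat} by $\omega_{ki}$ and sum over $k\in B$ and $i\in k$. Literals that are not alive contribute nothing to $\sum_k\Gamma_k$, and unsettled ones contribute at most $2\Theta U$. On the right side, the constraints $l\notin B$ contribute at most $L\theta^2$ for each $i$. A constraint $l\in B$ appears at the variable $i$ with total weight at most $1-\omega_{li}$, because $l\ne k$ in \eqref{eq:ehat}. Therefore
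\[
\sum_{k\in B}\Gamma_k\le(\sqrt\lambda+L\theta^2)N+2\Theta U+\chi^{-1}\sum_{l\in B}\sum_{i\in l}(1-\omega_{li})(E_l-\hat e_{li}).
\]
Since $\sum_{i\in l}(1-\omega_{li})=1+\gamma$, the inner sum equals $\Gamma_l+\gamma E_l$. Using $E_l\le2p\hat y_l$, we obtain
\[
(1-\chi^{-1})\sum_{k\in B}\Gamma_k\le(\sqrt\lambda+L\theta^2)N+2\Theta U+2p\gamma\Sigma.
\]
If $k\in B\cap\cC_2$, then two alive literals of $k$ carry total weight at least $1-\gamma\ge1/2$. So $\Gamma_k\ge c_0\hat y_k/2$. The constraints of $\cC_2\setminus B$ have $\hat y_k\le\theta^2$. Hence
\begin{equation}\label{eq:C2}
\sum_{k\in\cC_2}\hat y_k\le C_1\bigl((1+\theta^2)(M+N)+\Theta U+\gamma\Sigma\bigr).
\end{equation}
Here and below, $C_1$ and $C_2$ depend only on $p,\lambda,L,\tau$.

\smallskip\noindent{\bf Step 3: the remaining constraints.} Each $k\in\cC\setminus\cC_2$ contains a strong literal $\ell=(i,\pm)$. Those $k$ for which $\ell$ is unsettled contribute at most $\Theta U$ to $\Sigma$. If $\ell$ is settled, then it is strong at time $n+1$. So $d_i\le L$ and every $l\ni\bar\ell$ belongs to $\cC_2$. By \eqref{eq:lit},
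\[
\hat y_k\le L^2(L+1)\Bigl(w_i^2+\sum_{l\ni\bar\ell}\hat y_l\Bigr).
\]
When we sum over $k$, each $i$ occurs at most $L$ times and each $l$ at most $pL$ times. With \eqref{eq:C2}, this gives
\[
\Sigma\le C_2\bigl((1+\theta^2)(M+N)+\Theta U+\gamma\Sigma\bigr).
\]
Now fix $\gamma=\min\{1/4,1/(2C_2)\}$. This determines $\eps_0$ and $\theta$ independently of $\Theta$ and $n$. Since \eqref{eq:U} and $M\le2\alpha N$ hold w.h.p., we conclude that $\Sigma\le CN$, with $C$ independent of $\Theta$. As $\cG_n\subset\cC$, the proof is complete.\qed

\section{From soft to hard constraints}\label{sec:hard}

\begin{prop}\label{prop:compare}
Let $\alpha<2\alpha_*$. For every $\eps>0$ there is $\beta_0$ such that, for $\beta\ge\beta_0$ and large $N$, with probability at least $1-\eps$,
\[
V_N\le Z_N(\beta)\le e^{\eps N}V_N.
\]
\end{prop}

\subsection{Projection onto the cone}

Let $\Pi$ be the Euclidean projection onto $\cK$. For $b\ge1$ and $\delta>0$, define the set of almost feasible points
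\[
\mathcal A(b,\delta)=\bigl\{x:\ |x|^2\le bN,\ \#\{k:u_k\cdot x<-\delta\}\le\delta N\bigr\}.
\]

\begin{lemma}\label{lem:proj}
Let $\alpha<2\alpha_*$. For all $b\ge1$ and $\eps>0$ there is $\delta>0$ with the following property. For large $N$ and with probability at least $1-\eps$, every $x\in\mathcal A(b,\delta)$ satisfies $|(\Pi x-x)_i|\le\eps$ for all but $\eps N$ indices $i$.
\end{lemma}

\begin{proof}
By scaling we may assume $b=1$. We choose the constants in the following order.
\begin{enumerate}
\item Take $C$ from Proposition~\ref{prop:hardy}(a) for $\eps/4$, and an integer $J$ with $\sqrt{CL/J}\le\eps^3/4$.
\item By Proposition~\ref{prop:hardy}(b), take $\eps'$ such that, for each $n$, w.h.p.\ $J+1$ applications of $H\mapsto H^+$ turn any set of size at most $\eps'N$ into one of size at most $\eps N/2$.
\item Take $\theta$ from Proposition~\ref{prop:tight} for $\min\{\eps/4,\eps'/(2p)\}$.
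\item Take $n$ from Proposition~\ref{prop:hardy}(a) for $\Theta=\theta^2$.
\item Take $\delta\le\eps'/(2p)$ with $2\alpha\theta\delta\le\eps^3/4$.
\end{enumerate}
We work on the event that all the corresponding statements hold and $M\le2\alpha N$.

Let $x\in\mathcal A(1,\delta)$ and $w=\Pi x-x$. The optimality conditions for the projection give $y\ge0$ with
\[
w=G^Ty,\qquad y_k\,u_k\cdot(x+w)=0\ \text{ for all }k,\qquad|x|^2=|w|^2+|\Pi x|^2.
\]
In particular $y$ is a multiplier. Let $H$ be the set of variables of the constraints with $y_k>\theta$ or $u_k\cdot x<-\delta$. Then $|H|\le\eps'N$. Put $H_0=H^+$ and $H_{j+1}=H_j^+$. The sets $H_{j+1}\setminus H_j$ are disjoint, so there is $j<J$ with
\[
\sum_{i\in H_{j+1}\setminus H_j}w_i^2\le N/J.
\]
Let $w'$ equal $w$ outside $H_j$ and $0$ on $H_j$. Then $|w'|^2=\sum_ky_k\,u_k\cdot w'$, and we split this sum in three parts.

The constraints contained in $H_j$ contribute nothing. A constraint disjoint from $H_j$ contributes $y_ku_k\cdot w=-y_ku_k\cdot x\le\theta\delta$. Every other constraint is good and has $y_k\le\theta$, and its variables outside $H_j$ lie in $H_{j+1}$. By the Cauchy--Schwarz inequality and the degree bound, these last constraints contribute at most
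\[
\Bigl(\sum_{k\in\cG_n}\min(y_k^2,\theta^2)\Bigr)^{1/2}\Bigl(L\sum_{i\in H_{j+1}\setminus H_j}w_i^2\Bigr)^{1/2}\le N\sqrt{CL/J}.
\]
Hence $|w'|^2\le\eps^3N/2$. So at most $\eps N/2$ indices outside $H_j$ have $|w_i|>\eps$. Since $|H_j|\le\eps N/2$, we are done.
\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

The first inequality holds because $W$ vanishes on $[0,\infty)$. For the second, each of the finitely many probabilistic statements below is taken to fail with probability at most $\eps/10$, and we assume $M\le2\alpha N$.

By Proposition~\ref{prop:box}, there is $C_1$ with $V_N\ge e^{-C_1N}$. Choose $b\ge1$ with $\eta_N(|x|^2>bN)\le e^{-C_1N}$ for large $N$. If $\beta\delta W(-\delta)\ge C_1$, then
\begin{equation}\label{eq:ZA}
Z_N(\beta)\le\eta_N(\mathcal A(b,\delta))+2V_N.
\end{equation}
So it suffices to bound $\eta_N(\mathcal A(b,\delta))$ for one value of $\delta$.

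Let $t\in(0,1)$ be small, and let $x^\circ$ and $r_i$ be as in Proposition~\ref{prop:box}. By uniform integrability, there is $\eps_1>0$ such that
\begin{equation}\label{eq:count}
\sum_{J\subset\{1,\dots,N\},\ |J|\le\eps_1N}\ \prod_{i\in J}\frac3{t^{3/2}r_i}\le e^{tN}.
\end{equation}
Next, there is $r_0>0$ such that at most $\eps_1N/2$ of the $r_i$ are smaller than $r_0$. By Lemma~\ref{lem:proj}, there is then $\delta>0$ such that, for all $x\in\mathcal A(b,\delta)$, the vector $w=\Pi x-x$ has at most $\eps_1N/2$ coordinates with $|w_i|\ge tr_0$.

Round each $w_i$ toward zero to a multiple $z_i$ of $tr_i$. The vector $z=z(x)$ has at most $\eps_1N$ nonzero coordinates, and $|z|^2\le bN$. To count such vectors, bound the indicator of $|z|^2\le bN$ by $e^{tbN-t|z|^2}$, and use
\[
\sum_{m\in\mathbb Z}e^{-t^3r_i^2m^2}\le\frac3{t^{3/2}r_i}.
\]
By \eqref{eq:count}, $z(x)$ takes at most $e^{t(b+1)N}$ values.

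Since $|z_i-w_i|\le tr_i$ and $\cK$ is a convex cone,
\[
x+z+tx^\circ=\Pi x+t\Bigl(x^\circ+\frac{z-w}t\Bigr)\in\cK.
\]
The norm of this point is at most $|x|+t(\sqrt M+\sqrt N)$. So the Gaussian density there is at least $e^{-CtN}$ times the density at $x$, where $C$ depends only on $b$ and $\alpha$. It follows that each level set of the map $x\mapsto z(x)$ has Gaussian measure at most $e^{CtN}\eta_N(\cK)=e^{CtN}V_N$. Therefore
\[
\eta_N(\mathcal A(b,\delta))\le e^{(C+b+1)tN}V_N.
\]
Taking $t=\eps/(2(C+b+1))$ and using \eqref{eq:ZA} finishes the proof.\qed

\section{The model at positive temperature}\label{sec:soft}

In this section we prove Proposition~\ref{prop:soft}, for arbitrary $\alpha$ and $\beta$. We write $\cW_2$ for the quadratic Wasserstein distance. We use the following bound twice. If a measure has density proportional to $e^{-|x|^2/2-\phi(x)}$ and $|\partial_i\phi|\le D$, then integration by parts gives $\la x_i^2\ra\le1+D\la x_i^2\ra^{1/2}$. Hence
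\begin{equation}\label{eq:mom}
\la x_i^2\ra\le2+D^2.
\end{equation}

\subsection{Langevin dynamics}

On a finite system or on $\T$, consider the equations
\begin{equation}\label{eq:sde}
d\sigma_i=-\Bigl(\sigma_i+\beta\sum_{k\ni i}u_{ki}W'(u_k\cdot\sigma)\Bigr)dt+\sqrt2\,d\mathsf B_i,
\end{equation}
where the $\mathsf B_i$ are independent Brownian motions.

\begin{lemma}\label{lem:speed}
Suppose that two continuous processes $\sigma,\sigma'$ have the same initial value and satisfy \eqref{eq:sde}, with the same Brownian motions, at all variables of $B_n(i)$. If $D$ is the maximal degree in $B_n(i)$, then
\[
|\sigma_i(t)-\sigma_i'(t)|\le\frac{2(p\beta Dt)^{n+1}}{(n+1)!}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_j(t)$ be the maximum of $|\sigma(t)-\sigma'(t)|$ over $B_j(i)$. The linear term of the drift can only decrease the difference. Since $|W'|\le1$, we have $\Delta_n(t)\le2\beta Dt$. Since $W'$ is $1$-Lipschitz, $\Delta_j(t)\le p\beta D\int_0^t\Delta_{j+1}$ for $j<n$. Iterate.
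\end{proof}

On $\T$, the maximal degree in $B_n(o)$ is $o(n)$ almost surely. This follows from the Borel--Cantelli lemma, since $\E|B_n(o)|$ grows at most exponentially and Poisson tails are superexponential. So the bound of Lemma~\ref{lem:speed} tends to zero as $n\to\infty$, at every variable and locally uniformly in $t$. Consequently, \eqref{eq:sde} has a unique solution on $\T$ for every initial value. It is the limit of the dynamics in which the variables outside $B_n(o)$ are held fixed.

\subsection{Existence and uniqueness of the fixed point}

Each $\log\psi_k$ is $\beta$-Lipschitz. By \eqref{eq:mom}, $T_{\alpha,\beta}$ takes values in the compact convex set of laws with $\E\int t^2m(dt)\le2+\beta^2\E R^2$. It is continuous, because $\psi$ is positive, bounded by one, and pointwise continuous in the $m_j$. The Schauder--Tychonoff theorem gives a fixed point.

Let $\pi$ be any fixed point. By Kolmogorov's extension theorem, we can attach to each variable $i$ of $\T$ a measure $m_i$ with two properties. First, $m_i$ is obtained from the measures of its children by the rule defining $T_{\alpha,\beta}$. Second, given $B_n(o)$, the measures at depth $n$ are i.i.d.\ with law $\pi$. Given the tree and these measures, the probability measures on $\R^{B_n(o)}$ proportional to
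\begin{equation}\label{eq:tree}
\prod_{k\subset B_n(o)}e^{-\beta W(u_k\cdot x)}\prod_{\text{depth}(i)<n}\eta_1(dx_i)\prod_{\text{depth}(i)=n}m_i(dx_i)
\end{equation}
are consistent. They define a random configuration $\sigma'(0)$ whose root marginal is $m_o$. By \eqref{eq:tree}, its conditional law in a ball, given the outside, is the invariant law of the dynamics in that ball. So the solution $\sigma'(t)$ of \eqref{eq:sde} started from $\sigma'(0)$ is stationary.

Let $\sigma(t)$ be the solution started from $0$ with the same Brownian motions, and put $\Delta=\sigma-\sigma'$. We have $|\Delta_o(t)|\le|\sigma'_o(0)|+2\beta d_ot$, which justifies the identity
\[
\frac12\frac d{dt}\E\Delta_o^2=-\E\Delta_o^2-\beta\,\E\sum_{k\ni o}u_{ko}\Delta_o\bigl(W'(u_k\cdot\sigma)-W'(u_k\cdot\sigma')\bigr).
\]
Apply the Mecke formula to the last sum. The tree with one added constraint $k$ at the root consists of $k$ together with $p$ i.i.d.\ copies of $(\T,(m_i))$. By \eqref{eq:tree} and the uniqueness of the dynamics, the whole construction is symmetric in these copies. So the expectation of the sum equals
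\[
\alpha\,\E\bigl[(u_k\cdot\Delta)\bigl(W'(u_k\cdot\sigma)-W'(u_k\cdot\sigma')\bigr)\bigr],
\]
which is nonnegative because $W$ is convex. Hence $\E\Delta_o(t)^2\le Ce^{-2t}$.

Let $m^{(t)}$ be the conditional law of $\sigma_o(t)$ given $\T$. We have shown that
\begin{equation}\label{eq:mt}
\E\,\cW_2^2(m^{(t)},m_o)\le Ce^{-2t}.
\end{equation}
Since $m^{(t)}$ does not depend on $\pi$ and $m_o$ has law $\pi$, the fixed point is unique.

\subsection{Convergence of the marginals and of the free energy}

On the finite system, run \eqref{eq:sde} from $0$ and from a sample of $\mu_{N,\beta}$, with the same Brownian motions. By convexity, $|\sigma(t)-\sigma'(t)|\le e^{-t}|\sigma'(0)|$. Let $\mu^{(n)}_{N,\beta,t}$ be the law of $(\sigma_1(t),\dots,\sigma_n(t))$ given the disorder. By \eqref{eq:mom} and exchangeability,
\[
\E\,\cW_2^2\bigl(\mu^{(n)}_{N,\beta,t},\mu^{(n)}_{N,\beta}\bigr)\le Cne^{-2t}.
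\]
Fix $t$, and replace each $\sigma_i(t)$, $i\le n$, by the solution of the dynamics restricted to a ball of radius $j$ around $i$. By Lemma~\ref{lem:speed}, the error tends to zero in probability as $N\to\infty$ and then $j\to\infty$. The $n$ balls are disjoint w.h.p.\ and converge to independent balls of $\T$. So $\mu^{(n)}_{N,\beta,t}$ converges in law to a product of $n$ independent copies of $m^{(t)}$. Letting $t\to\infty$ and using \eqref{eq:mt} gives the convergence of the marginals.

Adding an independent constraint $u_0$ changes $\log Z_N(\beta)$ by
\[
\Xi=\log\int e^{-\beta W(u_0\cdot x)}\mu_{N,\beta}(dx).
\]
By Jensen's inequality, $-\beta\int|u_0\cdot x|\,\mu_{N,\beta}(dx)\le\Xi\le0$. So by \eqref{eq:mom}, $\E\Xi^2$ is bounded uniformly in $N$ and in the density $s\le\alpha$. By exchangeability and the convergence of $\mu^{(p)}_{N,\beta}$, the mean of $\Xi$ at density $s$ converges to the integrand in \eqref{eq:F}. This mean is the derivative in $s$ of $N^{-1}\E\log Z_N(\beta)$. Dominated convergence gives $N^{-1}\E\log Z_N(\beta)\to F(\alpha,\beta)$.

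Finally, the Poincar\'e inequality for Poisson processes \cite{LP} gives $\operatorname{Var}\log Z_N(\beta)\le\alpha N\,\E\Xi^2=O(N)$. This completes the proof of Proposition~\ref{prop:soft}.\qed

\section{Proof of Theorem \ref{thm:vol}}\label{sec:final}

Let $\alpha<2\alpha_*$. Since $Z_N(\beta)\ge V_N$, Propositions~\ref{prop:soft} and~\ref{prop:box} show that $F(\alpha)$ is finite. Propositions~\ref{prop:soft} and~\ref{prop:compare} then give $N^{-1}\log V_N\to F(\alpha)$ in probability.

We turn to the marginals. Let $\mathcal E$ be the event $\{Z_N(\beta)\le e^{\eps N}V_N\}$. On $\mathcal E$, the relative entropy of $\mu_N$ with respect to $\mu_{N,\beta}$ equals $\log(Z_N(\beta)/V_N)\le\eps N$. The measure $\mu_{N,\beta}$ has a log-concave density with respect to $\eta_N$. For such measures, Talagrand's transportation inequality bounds $\cW_2^2$ by twice the relative entropy \cite{OV}. Thus $\cW_2^2(\mu_N,\mu_{N,\beta})\le2\eps N$ on $\mathcal E$. Since $\mathcal E$ is invariant under relabeling of the variables,
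\[
\E\bigl[\1_{\mathcal E}\,\cW_2^2(\mu_N^{(n)},\mu_{N,\beta}^{(n)})\bigr]\le2n\eps.
\]
By Proposition~\ref{prop:compare}, the Prokhorov distance between the laws of $\mu_N^{(n)}$ and $\mu^{(n)}_{N,\beta}$ therefore tends to zero as $N\to\infty$ and then $\beta\to\infty$. For $n=1$, this and Proposition~\ref{prop:soft} show that $\pi(\alpha,\beta)$ is Cauchy as $\beta\to\infty$. Call its limit $\pi(\alpha)$. For general $n$, they give the stated convergence of $\mu_N^{(n)}$.

Now let $\alpha>2\alpha_*$, and take $c$ from Theorem~\ref{thm:cap}. By \eqref{eq:balls}, there is $c'>0$ such that, w.h.p., any $cN/2$ constraints include $c'N$ with pairwise disjoint supports. Indeed, the variables of a maximal disjoint subfamily have total degree at least $cN/2$.

Fix $\delta\in(0,1)$. W.h.p., every $x$ has either $cN/2$ constraints with $u_k\cdot x<-\delta$, or $cN/2$ constraints with $|u_k\cdot x|\le\delta$. For constraints with disjoint supports, the forms $u_k\cdot x$ are independent standard Gaussians under $\eta_N$. Hence w.h.p.
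\[
Z_N(\beta)\le e^{-\beta W(-\delta)cN/2}+2^M\delta^{c'N}.
\]
Letting $N\to\infty$ and then $\beta\to\infty$ gives $F(\alpha)\le\alpha\log2+c'\log\delta$. As $\delta$ is arbitrary, $F(\alpha)=-\infty$.\qed

\end{document}
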